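\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\En}{\mathbf E}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\pardeg}{pardeg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
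\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theo}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}

\title[Fano fibrations and parabolic polystability]{Constant scalar curvature
K\"ahler metrics on Fano fibrations and parabolic polystability in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a smooth projective variety fibred in Fano varieties over a curve. The
general fibre may have automorphisms and the singular fibres are arbitrary. Apart
from one borderline numerical case, we determine when the adiabatic anticanonical
classes contain K\"ahler metrics of constant scalar curvature. The criterion is a
polystability condition for the fibration together with a numerical condition on
its fibres. For a projective bundle of any rank blown up at points, it is the
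parabolic polystability of Mehta and Seshadri, with an explicit weight. For large
genus this correspondence extends to scalar-flat metrics.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed Riemann surface of genus $g$. By a \emph{Fano fibration}
we mean a surjective morphism $\pi:X\to\Sigma$ with connected fibres, where $X$ is
a smooth projective variety of dimension $n\ge2$ and $-K_X$ is $\pi$-ample. Let $F$
be a general fibre. The classes
$$
L_k=-K_{X/\Sigma}+kF,\qquad k\in\mathbb Q,
$$
are ample for large $k$, and we ask whether they contain K\"ahler metrics of
constant scalar curvature.\footnote{We abbreviate this to CSCK, and ``scalar-flat
K\"ahler'' to SFK.}

For a projective bundle $\PP(E)$ the answer is the polystability of $E$
\cite{Hong,ACGT}. For ruled surfaces with singular fibres, LeBrun and Singer
\cite{LS} and Rollin and Singer \cite{RS1,RS2} found that parabolic stability takes
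its place. Rollin and Singer built CSCK metrics on iterated blow-ups of
parabolically polystable ruled surfaces, and they asked for a two-way
correspondence. Rollin \cite{Ro} obtained one near a boundary ray of the K\"ahler
cone. In higher dimension, Fine \cite{Fine}, Dervan and Sektnan \cite{DS1} and Ortu
\cite{Ortu} constructed CSCK metrics on fibrations, but only on submersions.
Hattori \cite{Ha2} treated singular fibres for Calabi--Yau fibrations.

In this paper we allow both of the features that give rise to parabolic stability.
The general fibre may have automorphisms, or even be strictly K-semistable, and the
singular fibres may be reducible, non-reduced or K-unstable.

\subsection{Statement of results}

Put
$$
d=(-K_F)^{n-1},\qquad \lambda=-\frac{(-K_{X/\Sigma})^n}{nd},\qquad
t_*=\max\Big(0,\,1-g-\frac\lambda2\Big).
$$
Thus $\lambda$ is the normalised CM degree. In \S\ref{sec:def} we define the
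\emph{polystability} of $\pi$, a condition on the valuations whose centre dominates
$\Sigma$. We also define a \emph{threshold} $t_P$ for each fibre $\pi^{-1}(P)$, and
put $t(X)=\inf_Pt_P$. A K-semistable fibre has $t_P=1$.

\begin{theointro}\label{thA}
Let $\pi:X\to\Sigma$ be a Fano fibration.
\begin{enumerate}
\item If $\pi$ is polystable and $t(X)>t_*$, then $c_1(L_k)$ contains a CSCK metric
for all sufficiently large $k$.
\item If $c_1(L_k)$ contains a CSCK metric for arbitrarily large $k$, then $\pi$ is
polystable and $t(X)\ge t_*$.
\end{enumerate}
\end{theointro}

\begin{rmk}
The theorem leaves open only the case $t(X)=t_*$. If all fibres are K-semistable,
and $g\ge1$ or $\lambda>0$, then polystability is necessary and sufficient. In
general one may think of $2\pi t_P$ as a cone angle at $P$. The condition
$t(X)>t_*$ then plays the part of the ``good orbifold'' condition in \cite{RS2}.
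\end{rmk}

Stability can be tested by a slope inequality that does not involve $k$. Let $A(v)$
be the log discrepancy of a valuation $v$ of the generic fibre, and $S(v)$ its
expected vanishing order there. The \emph{slope} $\slope(v)$ is defined in
\eqref{eq:slope}.

\begin{theointro}\label{thB}
A Fano fibration is stable if and only if its generic fibre is K-semistable and
$\slope(v)>0$ for every non-trivial valuation $v$ of the generic fibre with
$A(v)=S(v)$.
\end{theointro}

If the geometric generic fibre is K\"ahler--Einstein, the valuations to be tested
come from real one-parameter subgroups of its automorphism group. They take the
place of subbundles.

\subsection{Parabolic bundles of higher rank}\label{sec:introex}

Let $E\to\Sigma$ be a vector bundle of rank $r\ge2$. Choose distinct points
$P_1,\dots,P_N\in\Sigma$, with $N\ge1$, and lines $Q_j\subset E_{P_j}$. The blow-up
$X$ of the bundle of lines $\PP(E)$ at $Q_1,\dots,Q_N$ is a Fano fibration of
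dimension $r$. For a subbundle $E'\subset E$ put
$$
\pardeg E'=\deg E'+\alpha\,\#\{j:Q_j\subset E'\},\qquad
\alpha=2\Big(1-\frac1r\Big)^r .
$$
Parabolic (semi, poly)stability is meant with respect to this degree \cite{MS}. We
shall see that $\lambda=N\alpha/2$.

\begin{theointro}\label{thC}
There is an absolute constant $C$ with the following property. Assume that $g\ge1$
or $N\ge3$. Let $k$ satisfy
$$
k\ge Cr^4N^2,\qquad (r-1)(k-\lambda)\ge 2g-2+\lambda .
$$
Then $c_1(L_k)$ contains a CSCK metric if and only if the parabolic bundle is
polystable. In particular, if $2g-2\ge Cr^5N^2$, one of the classes $c_1(L_k)$
contains an SFK metric if and only if the parabolic bundle is polystable.
\end{theointro}

The second inequality on $k$ says that the total scalar curvature is non-negative.
In the strictly polystable case the metrics have torus symmetry.

\subsection{Method}

We use the solution of the Yau--Tian--Donaldson problem by Boucksom and Jonsson
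\cite{BJ4}, which builds on work of Chen--Cheng \cite{CC} and Li \cite{Li}. It
reduces existence to the positivity of the non-Archimedean K-energy. We view a test
configuration of $X$ as a family over a surface and prove three inequalities for it.
The first compares it with its determinant, the second is of Bogomolov type, and
the third comes from the canonical bundle formula. A Dirichlet estimate on the
Berkovich curve $\Sigma^{\an}$ combines them.

\section{Stability of Fano fibrations}\label{sec:def}

\subsection{Definitions}

We write
$$
\KK=\CC(\Sigma),\qquad \kappa=2g-2,\qquad \ell=k-\lambda,\qquad
V_m=\pi_*\cO(-mK_{X/\Sigma}),\qquad \rho_m=\rk V_m .
$$
Then $L_k^n=nd\ell$ and $h^0(mL_k)\sim m\rho_m\ell$. We only consider $k$ for which
$L_k$ is ample, and $m$ is always large and divisible. The generic fibre is $X_\eta$.

Valuations of $\CC(X)$ are real-valued, with finite log discrepancy $A(v)$.
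Divisorial valuations include rational multiples and the trivial valuation. A
non-trivial valuation is \emph{horizontal} if it is trivial on $\KK$. In that case,
and for the trivial valuation, we put $b(v)=0$. Otherwise $v$ restricts to
$b(v)\ord_P$ for some $P\in\Sigma$ and $b(v)>0$, and we call it \emph{vertical} over
$P$.

A basis $(s_i)$ of $H^0(X,mL_k)$ gives a \emph{basis type divisor}
$\sum\dv(s_i)/(m\,h^0(mL_k))$ \cite{FO}. Let $S_{k,m}(v)$ be the largest value of
$v$ on such a divisor, and $S_k(v)=\lim_mS_{k,m}(v)$ \cite{BlJ}. For $v$ horizontal
or divisorial we also put
$$
S(v)=\lim_{m\to\infty}\ \max_{(s_i)}\ \frac1{m\rho_m}\sum_iv(s_i).
$$
Here $(s_i)$ runs over the bases of the stalk of $V_m$, taken at the generic point
if $b(v)=0$, and at $P$ if $v$ is vertical over $P$. The vertical version is the
relative invariant of \cite{BLXZ}; the limit exists by Lemma~\ref{lem:vol} below.
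The maximum is attained by an \emph{orthogonal} basis, that is, one with
$v(\sum f_is_i)=\min_i\big(v(f_i)+v(s_i)\big)$ for $f_i\in\KK$. In the vertical case
one obtains it by lifting a basis of $V_m|_P$ compatible with the induced
filtration, and then $v(s_i)=O(m)$.

K-semistability of $X_\eta$ means that $A\ge S$ on horizontal valuations. It is
enough to check this on divisorial ones \cite{BlJ}. A \emph{product valuation} is
the weight valuation of a real one-parameter subgroup of an algebraic torus in
$\Aut(X)$.

\begin{dfn}
The fibration is \emph{polystable} if, for all large $k$, every horizontal
valuation satisfies $A(v)\ge S_k(v)$, with equality only for product valuations. It
is \emph{stable} if the inequality is always strict. The \emph{threshold} of the
fibre over $P$ is
$$
t_P=\inf\Big\{\frac{A(v)-S(v)}{b(v)}:\ v\text{ divisorial and vertical over }P\Big\}.
$$
\end{dfn}

\subsection{Horizontal valuations}

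\begin{lemma}\label{lem:conc}
If $v$ is horizontal, $k\mapsto\ell\,(S(v)-S_k(v))$ is concave and non-decreasing.
If $v$ is also divisorial, then $S_k(v)\to S(v)$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Let $W^\tau\subset V_m$ be the subbundle of sections with $v\ge\tau$, and write
$W(j)$ for the twist by $j$ times the point $\pi(F)$. Then
\begin{equation}\label{eq:Sk}
\ell S_k(v)=\lim_m\frac1{m^2\rho_m}\int_0^\infty h^0(\Sigma,W^\tau(mk))\,d\tau,
\qquad S(v)=\lim_m\frac1{m\rho_m}\int_0^\infty\rk W^\tau\,d\tau .
\end{equation}
The increments of $j\mapsto h^0(W(j))$ are non-decreasing and at most $\rk W$. This
proves the first claim. If $v$ is divisorial, Fujita approximation on $X_\eta$ gives
$\liminf\vol(L_k-\tau v)/(nk)\ge\vol(-K_{X_\eta}-\tau v)$, so
$\liminf S_k(v)\ge S(v)$. The opposite inequality follows from the first claim.
\end{proof}

The \emph{slope} of a horizontal valuation is
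\begin{equation}\label{eq:slope}
\slope(v)=\lim_{k\to\infty}\ell\,\big(S(v)-S_k(v)\big)\in\RR\cup\{+\infty\}.
\end{equation}
By the lemma, $k\mapsto\ell(A(v)-S_k(v))$ is concave, and it is non-decreasing when
$A(v)\ge S(v)$. A non-negative concave function on $[k_1,\infty)$ that vanishes at
an interior point vanishes identically. We shall use this fact twice.

\begin{lemma}\label{lem:basis}
Suppose that $A\ge\delta S_k$ on horizontal divisorial valuations, and let
$0<\delta'<\delta$. For large $m$, the pair $(X,\delta'D)$ is klt along $X_\eta$ for
every basis type divisor $D$ of $mL_k$. Hence $A\ge\delta S_k$ on all horizontal
valuations.
\end{lemma}

\begin{proof}
For large $m$ one has $S_{k,m}\le(1+\varepsilon)S_k$ uniformly in the valuation
\cite[Corollary 3.6]{BlJ}.
\end{proof}

\subsection{Vertical valuations}

\begin{lemma}\label{lem:vol}
Let $v$ be divisorial and vertical, with $b=b(v)$. There are constants $c_0,\tau_0$
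and a function $c(\tau)$, all independent of $k$, such that
$$
\vol(L_k-\tau v)=nd\,(\ell-c(\tau))\quad\text{for }0\le\tau\le b(k-c_0),
$$
and $c(\tau)=(\tau-S(v))/b$ for $\tau\ge\tau_0$.
\end{lemma}

\begin{proof}
Take an orthogonal basis $(s_i)$. The sections with $v\ge m\tau$ form a subsheaf of
$V_m$ of colength $\sum_i\lceil(m\tau-v(s_i))/b\rceil_+$. It contains
$V_m(-\lceil m\tau/b\rceil P)$. So its twist by $mk$ has no $H^1$ for large $m$,
provided that $L_{k-\tau/b}$ is ample. Since the volume is a limit, the colength
divided by $m\rho_m$ has a limit $c(\tau)$. For $\tau\ge\tau_0$ every term of the sum
is positive.
\end{proof}

\begin{lemma}\label{lem:t1}
If $F_P=\pi^{-1}(P)$ is a K-semistable klt Fano variety, then $t_P=1$.
\end{lemma}

\begin{proof}
A basis of the stalk of $V_m$ at $P$ defines a divisor $D$ whose restriction to
$F_P$ is of basis type. So $(F_P,\delta_mD|_{F_P})$ is log canonical, where
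$\lim\delta_m\ge1$ \cite{BlJ}. By inversion of adjunction, $(X,F_P+\delta_mD)$ is log
canonical near $F_P$. Hence $A-b\ge S$ over $P$. Equality holds for $\ord_{F_P}$.
\end{proof}

\section{The K-energy of a Fano fibration}

\subsection{Facts about the non-Archimedean K-energy}\label{sec:facts}

We recall what we need from \cite{BJ1,BJ2,BJ3}, for the polarisation $L_k$.

A test configuration $(\cX,\cL)\to\PP^1$ dominating $X\times\PP^1$ has $\cL=L_k+D$,
with $D$ supported on the central fibre. Its potential is the function
$\varphi(v)=\bar v(D)$ on the Berkovich space $X^{\an}$. Here $\bar v$ is the Gauss
extension of $v$, which takes the value $1$ on the coordinate $\varpi$ of $\PP^1$.
For $\cL$ relatively ample put
$$
\En=\frac{\cL^{n+1}}{(n+1)nd\ell},\qquad \En_F=\frac{F\cdot\cL^n}{nd}.
$$
The Monge--Amp\`ere measure $\MA(\varphi)$ integrates the function attached to a
divisor $G$ on the central fibre to $G\cdot\cL^n/(nd\ell)$. These three objects
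extend to the space $\mathcal E^1$ of potentials of finite energy, and they are
continuous under uniform convergence.

The \emph{energy} of a probability measure is
$\|\mu\|=\sup_\varphi\big(\En(\varphi)-\int\varphi\,d\mu\big)$. When it is finite,
the supremum is attained exactly at the solutions of $\MA(\varphi)=\mu$, which are
unique up to a constant. One has $\|\delta_v\|=S_k(v)$. A measure is
\emph{divisorial} if it is a finite convex combination of Dirac masses at divisorial
valuations. Its potential is then a uniform limit of potentials of ample test
configurations, which we may take to dominate $X\times\PP^1$.

The energy is $C^1$ and homogeneous of degree one in the polarisation, and
$\partial_k\|\mu\|=(\En_F-\En)/\ell$. The K-energy of $\varphi$ is $\beta(\MA(\varphi))$,
where $\beta=\Ent+\nabla_{K_X}\|\cdot\|$ and $\Ent(\mu)=\int A\,d\mu$. Since
$K_X\equiv-L_k+(k+\kappa)F$,
\begin{equation}\label{eq:beta}
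\beta(\mu)=\Ent(\mu)-\|\mu\|+(k+\kappa)\,\partial_k\|\mu\|
=\Ent(\mu)-\|\mu\|+\gamma\,(\En_F-\En),
\end{equation}
where
$$
\gamma=\frac{k+\kappa}{\ell}.
$$
Every measure of finite energy is a weak limit of divisorial measures along which
$\|\cdot\|$ and $\beta$ converge. The entropy is weakly lower semicontinuous.

\begin{theo}[Boucksom--Jonsson {\cite[Theorem A]{BJ4}}]\label{th:ytd}
The class $c_1(L_k)$ contains a CSCK metric if and only if $\beta(\mu)\ge0$ for
every measure of finite energy, with equality only when $\mu=\delta_v$ for a product
valuation $v$ (possibly trivial).
\end{theo}

\subsection{Three inequalities}

The space $\Sigma^{\an}$ is a tree. It has a root $o$ and, for each $P\in\Sigma$, a leg
$\{b\ord_P\}$ parametrised by $b\in[0,\infty]$. For functions on it put
$\ip{f,f'}=\sum_P\int\partial_bf\,\partial_bf'\,db$.

Let $\mu$ be a divisorial measure. Denote by $\nu_P(b)$ the mass of the valuations
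over $P$ with $b(v)>b$. Define a function $u$ on $\Sigma^{\an}$ and a number $Q$ by
$$
u(b\ord_P)=\int_0^b\nu_P,\qquad Q=\ip{u,u}.
$$
We regard functions on $\Sigma^{\an}$ as functions on $X^{\an}$. Integration by parts
gives
\begin{equation}\label{eq:parts}
\int f\,d\mu=f(o)+\ip{f,u},\qquad Q=\int u\,d\mu\le\int b\,d\mu .
\end{equation}

\begin{prop}\label{prop:three}
Assume that $A\ge S_{k_1}$ on horizontal valuations. Let $k\ge k_1$ and
$\ell_1=k_1-\lambda$. Let $\mu=\MA(\varphi)$ be divisorial. There are numbers
$q\in\RR$ and $s_P\ge0$, with $\sum_Ps_P\le k$, such that
\begin{align}
\varphi(v)+S(v)&\ge\En_F-\ell\,u(v),\label{eq:a}\\
\En_F-\En&\ge\frac{\ell Q}2-\frac{\ell_1}{\ell}\,q,\label{eq:b}\\
\varphi(v)+A(v)&\ge\En_F+q-s_P\,b(v)\label{eq:c}
\end{align}
for every $v$ in the support of $\mu$. In \eqref{eq:c}, $P$ is the point under $v$
when $b(v)>0$.
\end{prop}

\begin{proof}
It suffices to treat the potential of an ample test configuration $(\cX,\cL)$
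dominating $X\times\PP^1$. For it we prove \eqref{eq:a} and \eqref{eq:c} at every
divisorial $v$, the latter up to an arbitrarily small error, and with
$|q|\le2\sup|\varphi|$. The general case follows by uniform approximation. Indeed
$u$ converges pointwise and $Q$ is lower semicontinuous under weak convergence of
measures. Moreover $q$, and the finitely many $s_P$ that matter, converge along a
subsequence.

\smallskip
\emph{Step 1: a family over a surface.} The map $\cX\to\Sigma\times\PP^1$ is flat
outside finitely many points of $\Sigma\times\{0\}$. Flattening it equivariantly, we
obtain a smooth blow-up $\cS$ of $\Sigma\times\PP^1$ and a flat map $p:\cX'\to\cS$ for
which $\cL$ is $p$-ample. We may blow up $\cS$ further. A divisor $G$ on the central
fibre of $\cS$ defines a piecewise linear function on $\Sigma^{\an}$, and
$$
G\cdot F=G(o),\qquad G\cdot G'=-\ip{G,G'} .
$$
Here $F$ also denotes a general fibre of $\cS\to\Sigma$.

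For large $m$ the sheaf $\cW_m=p_*\cL^m$ is locally free. Away from the central
fibre it is the pull-back of $V_m(mk)$. So $\det\cW_m$ differs from the pull-back of
$\det V_m(mk)$ by a divisor $G_m$ on the central fibre. By Riemann--Roch,
$G_m/(m\rho_m)$ converges to a divisor $G$, and
\begin{equation}\label{eq:RR}
p_*(\cL^n)\equiv nd\,(\ell F+G),\qquad
\frac{\mathrm{ch}_2(\cW_m)}{m^2\rho_m}\longrightarrow\ell\,\En .
\end{equation}
Thus $G(o)=\En_F$. The projection formula gives
$\int G'\,d\mu=G'(o)-\ip{G',G}/\ell$ for every $G'$ on every blow-up of $\cS$.
Comparing with \eqref{eq:parts}, we find
\begin{equation}\label{eq:G}
G=\En_F-\ell u .
\end{equation}

A section $s\in H^0(X,mL_k)$ has \emph{weight} at least $w$ if $\varpi^{-w}s$ extends
across the central fibre of $\cX$. In that case
\begin{equation}\label{eq:weight}
v(s)+m\varphi(v)\ge w\quad\text{for every divisorial }v.
\end{equation}
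At the generic point of $\Sigma\times\{0\}$, the sheaf $\cW_m$ is a $\CC^*$-invariant
lattice. It therefore defines a decreasing filtration of $V_m$ by subbundles $W^w$.
Since $\cL$ is ample over $\PP^1$, for large $m$ the generic fibre of $W^w$ is spanned
over $\KK$ by the sections of $mL_k$ of weight at least $w$.

The subspaces $H^0(\Sigma,W^w(mk_1))$ filter $H^0(X,mL_{k_1})$. Let $\En_1$ be a
limit, along a subsequence, of the mean of the jumps of this filtration divided by
$m$. We put $q=\En_1-\En_F$.

\smallskip
\emph{Step 2: proof of \eqref{eq:a}.} We may assume that the image $x\in\Sigma^{\an}$
of $v$ corresponds to a component $\Gamma$ of the central fibre of $\cS$. Let $(s_i)$
be an orthogonal basis for $v$. Write a frame of $\cW_m$ at the generic point of
$\Gamma$ as $\sum_if_{ai}s_i$, with $f_{ai}\in\KK(\varpi)$. Each member of the frame
has $\bar v\ge-m\varphi(v)$. The basis is also orthogonal for $\bar v$, so
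$\bar v(f_{ai})\ge-v(s_i)-m\varphi(v)$. Hence
$$
G_m(x)=-\bar v\big(\det(f_{ai})\big)\le\sum_i\big(v(s_i)+m\varphi(v)\big).
$$
Divide by $m\rho_m$, let $m\to\infty$ and use \eqref{eq:G}.

\smallskip
\emph{Step 3: proof of \eqref{eq:b}.} Adding a constant to $\varphi$, we may assume
that all jumps are non-negative. Refine $(W^w)$ to a full flag of subbundles of
$V_m(mk)$. Its quotients are line bundles, with degrees $d_i$ and jumps $w_i$. The
flag extends to a flag of saturated subsheaves of $\cW_m$. The quotients of the
latter are torsion-free of rank one, with first Chern classes $d_iF+G^i$, where
$G^i(o)=w_i$ and $\sum G^i=G_m$. Consequently
$$
\mathrm{ch}_2(\cW_m)\le\frac12\sum_i(d_iF+G^i)^2
\le\sum_id_iw_i-\frac{\ip{G_m,G_m}}{2\rho_m},
$$
by the Cauchy--Schwarz inequality. By Riemann--Roch on $\Sigma$,
\begin{align*}
\sum_id_iw_i&=m(k-k_1)\sum_iw_i+\sum_{w\ge1}\deg W^w(mk_1)\\
&\le m(k-k_1)\sum_iw_i+\sum_{w\ge1}h^0(W^w(mk_1))+O(m\rho_m).
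\end{align*}
Divide by $m^2\rho_m$ and use \eqref{eq:RR} and \eqref{eq:G}. We get
$$
\ell\,\En\le(\ell-\ell_1)\En_F+\ell_1\En_1-\tfrac12\ell^2Q,
$$
which is \eqref{eq:b}.

\smallskip
\emph{Step 4: proof of \eqref{eq:c}.} Fix a small rational $\varepsilon>0$. Take a
basis $(s_i)$ of $H^0(X,mL_{k_1})$ compatible with the filtration, and let $w_i$ now
denote its jumps. By Lemma~\ref{lem:basis}, $1-\varepsilon$ times its basis type
divisor is klt along $X_\eta$.

Replace each $s_i$ by a general section of $mL_k$ of weight at least $w_i$. On
$X_\eta$, the base ideal of these sections contains $s_i$, by Step 1. By Bertini's
theorem the divisor therefore stays klt along $X_\eta$. Add $\varepsilon/m$ times a
general member of $|mL_k|$. We obtain an effective divisor $D\sim_{\mathbb Q}L_k$,
klt along $X_\eta$. By \eqref{eq:weight},
$$
v(D)+\varphi(v)\ge\En_1-o(1)\quad\text{for every divisorial }v,
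$$
where the error is independent of $v$ and tends to $0$ as $m\to\infty$ and then
$\varepsilon\to0$.

Put $s_P=1-\inf_v\big(A(v)-v(D)\big)/b(v)$, where $v$ runs over the divisorial
valuations that are vertical over $P$. Then $s_P\ge0$, and $\sum s_PP$ is the
discriminant of the klt-trivial fibration $(X,D)\to\Sigma$. The divisor $K_X+D$ is
$\mathbb Q$-linearly equivalent to the pull-back of a divisor of degree $\kappa+k$.
The moduli part of the canonical bundle formula has non-negative degree
\cite{Ka,Am}, so $\sum s_P\le k$. Finally $A(v)-v(D)\ge-s_Pb(v)$ for every divisorial
$v$, which gives \eqref{eq:c}.
\end{proof}

\subsection{The main estimate}

Assume that $t=t(X)>t_*$, and put
$$
\theta=\min\Big(1,\,1+\frac{\kappa+\lambda}{2t}\Big)>0,\qquad
C_k=2+2\sqrt{\ell/t}+\frac{|\lambda|}t .
$$

\begin{prop}\label{prop:main}
Suppose that $A\ge S$ and $A\ge S_{k_1}$ on horizontal valuations, and that
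$t>t_*$. Let $k\ge k_1$ satisfy
\begin{equation}\label{eq:k}
\gamma\ge0,\qquad (1+\gamma)\,\ell_1\,C_k\le\tfrac12\theta\ell .
\end{equation}
Then every measure $\mu$ of finite energy satisfies
$$
\beta(\mu)\ge\frac{\theta t}2\int b\,d\mu,\qquad
2\beta(\mu)\ge\Ent(\mu)-\|\mu\| .
$$
\end{prop}

\begin{proof}
The function $b$ is lower semicontinuous on $X^{\an}$. By \S\ref{sec:facts} we may
thus assume that $\mu=\MA(\varphi)$ is divisorial. Put
$$
T=\int\big(A+\varphi-\En_F+\ell u\big)\,d\mu .
$$
By \eqref{eq:a} the integrand is at least $A-S\ge tb$. Hence
\begin{equation}\label{eq:T}
T\ge t\int b\,d\mu\ge tQ .
\end{equation}
Since $\|\mu\|=\En-\int\varphi\,d\mu$, formula \eqref{eq:beta} becomes
$$
\beta=T-\ell Q+(1+\gamma)(\En_F-\En).
$$
We have $(\gamma-1)\ell=\kappa+\lambda$. So \eqref{eq:b} and \eqref{eq:T} give
\begin{equation}\label{eq:lower}
\beta\ge T+\frac{\kappa+\lambda}2\,Q-(1+\gamma)\frac{\ell_1}\ell\,q
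\ge\theta T-(1+\gamma)\frac{\ell_1}{\ell}\,q .
\end{equation}

We claim that $q\le C_kT$. We may assume that $q>0$. On the finitely many legs
charged by $\mu$, consider the function
$$
f=\max\big(0,\ q-s_Pb+\ell u\big).
$$
By \eqref{eq:a} and \eqref{eq:c}, the integrand of $T$ is at least $f$. Therefore
\eqref{eq:parts} gives
\begin{equation}\label{eq:f}
q+\ip{f,u}=\int f\,d\mu\le T .
\end{equation}
Wherever $\partial_bf\ne0$ we have $\ell\,\partial_bu=\partial_bf+s_P$. Since $f\ge0$
and $f(o)=q$, it follows that
$$
\ell\ip{f,u}=\ip{f,f}+\sum_Ps_P\int_0^\infty\partial_bf\,db\ge\ip{f,f}-kq .
$$
Together with \eqref{eq:f} this yields $\ip{f,f}\le\ell T+\lambda q$. The terms of
order $kq$ have cancelled, and this is the point of the bound $\sum s_P\le k$. Now
apply \eqref{eq:f}, the Cauchy--Schwarz inequality and \eqref{eq:T}:
$$
q\le T+\sqrt{(\ell T+|\lambda|q)\,T/t}
\le T+\sqrt{\ell/t}\;T+\frac q2+\frac{|\lambda|}{2t}\,T .
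$$
This proves the claim.

By \eqref{eq:k} and \eqref{eq:lower} we obtain $\beta\ge\theta T/2$, and the first
inequality follows from \eqref{eq:T}. For the second, \eqref{eq:beta} and
\eqref{eq:b} give
$$
\Ent(\mu)-\|\mu\|=\beta-\gamma(\En_F-\En)
\le\beta+\gamma\frac{\ell_1}\ell\,C_kT\le\beta+\frac{\theta T}2\le2\beta .
\qedhere
$$
\end{proof}

\begin{cor}\label{cor:exist}
In the situation of Proposition~\ref{prop:main}, suppose that every horizontal
valuation with $A(v)=S_k(v)$ is a product valuation. Then $c_1(L_k)$ contains a CSCK
metric.
\end{cor}

\begin{proof}
We have $\beta\ge0$. Suppose that $\beta(\mu)=0$, with $\mu=\MA(\varphi)$. Then $\mu$
is carried by valuations with $b=0$, and $\Ent(\mu)\le\|\mu\|$. For such a valuation,
Lemma~\ref{lem:conc} gives $A\ge S_k$, so
$$
\En(\varphi)-\varphi(v)\le\|\delta_v\|=S_k(v)\le A(v).
$$
The integral of the left side against $\mu$ is $\|\mu\|$, and that of the right side
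is $\Ent(\mu)$. Hence both inequalities are equalities for $\mu$-almost every $v$.
For such a $v$, the first equality gives $\mu=\MA(\varphi)=\delta_v$, and the second
shows that $v$ is a product valuation. Theorem~\ref{th:ytd} applies.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thA}]
(1) Polystability provides $k_1$. Letting $k\to\infty$ in Lemma~\ref{lem:conc} shows
that $X_\eta$ is K-semistable. As $k\to\infty$ we have $\gamma\to1$ and
$C_k=O(\sqrt\ell)$. So \eqref{eq:k} holds for large $k$, and
Corollary~\ref{cor:exist} applies.

(2) By Theorem~\ref{th:ytd}, $\beta\ge0$ for $k$ in an unbounded set $I$. We may
assume that $\gamma\ge0$ on $I$.

Let $v$ be horizontal. Lemma~\ref{lem:conc} gives $\partial_k(\ell S_k)\le S$. So
\eqref{eq:beta} yields
\begin{equation}\label{eq:hor}
\beta(\delta_v)\le A-S_k+\gamma\,(S-S_k)=(1+\gamma)(A-S_k)-\gamma\,(A-S).
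\end{equation}
Suppose first that $v$ is divisorial. Letting $k\to\infty$ in $I$ gives
$A(v)\ge S(v)$. Then \eqref{eq:hor} gives $A(v)\ge S_{k_1}(v)$ for a fixed $k_1\in I$.
By Lemmas~\ref{lem:conc} and~\ref{lem:basis}, $A\ge S_k$ for all $k\ge k_1$ and all
horizontal valuations.

If $A(v)=S_k(v)$ for some $k>k_1$, concavity shows that $S_k(v)=A(v)$ for all
$k\ge k_1$. Then $\beta(\delta_v)=0$ by \eqref{eq:beta}, and $v$ is a product
valuation by Theorem~\ref{th:ytd}. Thus $\pi$ is polystable.

Now let $v$ be divisorial and vertical, and let
$\mu=(1-\varepsilon)\delta_{\rm triv}+\varepsilon\delta_v$ with $0<\varepsilon<1$. By
the Legendre formula for the energy of a divisorial measure \cite{BJ2,MW},
$$
\|\mu\|=\sup_{\tau\ge0}\Big(\frac1{nd\ell}\int_0^\tau\vol(L_k-\sigma v)\,d\sigma
-(1-\varepsilon)\tau\Big).
$$
The function of $\tau$ is concave. By Lemma~\ref{lem:vol}, for
$\tau_0\le\tau\le b(k-c_0)$ it equals
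$$
\varepsilon\tau-\frac1\ell\Big(\frac{(\tau-S)^2}{2b}+c_1\Big),
$$
with $c_1$ independent of $k$ and $\tau$. The critical point
$\tau=S+\varepsilon b\ell$ lies in this range for large $k$. Hence
$\|\mu\|=\varepsilon S+\frac12\varepsilon^2b\ell-c_1/\ell$, and \eqref{eq:beta} gives
$$
\beta(\mu)=\varepsilon(A-S)+\tfrac12\varepsilon^2b\,(\kappa+\lambda)+O(1/k).
$$
Let $k\to\infty$ in $I$, and then let $\varepsilon$ tend to $0$ and to $1$. We obtain
$(A-S)/b\ge t_*$.
\end{proof}

\section{Parabolic structures in higher rank}

Let $X$ be as in \S\ref{sec:introex}, and put $\Delta=(1-1/r)^r=\alpha/2$.

\subsection{Numerical invariants}

The bundle $V_m$ is the subsheaf of $\Sym^{rm}E^*\otimes(\det E)^m$ of polynomials
that vanish to order $m(r-1)$ at each $Q_j$. Write monomials as $x^{my}$, with $y$ in
the simplex $\{y_i\ge0,\ \sum y_i=r\}$. Near $P_j$, choose a coordinate $\zeta$ on
$\Sigma$ and a frame of $E$ with $Q_j=\CC e_1$. Then $V_m$ is generated by the sections
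\begin{equation}\label{eq:lattice}
\zeta^{m(y_1-1)_+}\,x^{my}.
\end{equation}

For the uniform probability measure on the simplex, each $y_i$ has mean $1$, and the
set $\{y_1>s\}$ has mass $(1-s/r)^{r-1}$. It follows that $(y_1-1)_+$ has mean
$\Delta$, that $(y_1-1)_+^2$ has mean $2\Delta\frac{r-1}{r+1}$, and that
$$
\mathrm{Cov}(y_i,y_l)=\frac r{r+1}\Big(\delta_{il}-\frac1r\Big).
$$
The weight $\alpha$ is chosen so that the function
\begin{equation}\label{eq:psi}
\psi(y_1)=(y_1-1)_+-\alpha(y_1-1)
\end{equation}
is uncorrelated with $y_1$, and hence with every $y_i$ by symmetry. It has mean
$\Delta$ and takes values in $[0,r-1]$.

\begin{lemma}\label{lem:num}
We have $\lambda=N\Delta$ and $t(X)=1-\Delta$.
\end{lemma}

\begin{proof}
The bundle $\Sym^{rm}E^*\otimes(\det E)^m$ has degree zero. By \eqref{eq:lattice},
$V_m$ has colength $m\rho_m(\Delta+o(1))$ in it at each $P_j$. This gives $\lambda$,
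because $\deg V_m\sim-\lambda m\rho_m$.

Let $v$ be vertical. The difference $A(v)-v(s)/m$ is the same whether the
anticanonical section $s$ is regarded on $X$ or on $\PP(E)$. Passing to a sublattice
raises $\sum v(s_i)$, for an orthogonal basis, by $b(v)$ times the colength. So over
$P_j$ the function $A-S$ of $X$ is that of $\PP(E)$ minus $\Delta b$. Now apply
Lemma~\ref{lem:t1} to $\PP(E)$.
\end{proof}

\subsection{Slopes}

Take a full flag of subbundles $E_1\subset\dots\subset E_r=E$ and numbers
$0=\xi_1\le\dots\le\xi_r\ne0$. They define a horizontal valuation $v_\xi$, which is
monomial with $v_\xi(x^{my})=m\,\xi\cdot y$ in any frame adapted to the flag. It
satisfies $A=S=\sum\xi_i$.

\begin{lemma}\label{lem:slope}
Every horizontal valuation with $A=S$ is of this form, and
$$
\slope(v_\xi)=\frac r{r+1}\sum_{i=1}^{r-1}(\xi_{i+1}-\xi_i)
\Big(\frac ir\pardeg E-\pardeg E_i\Big).
$$
\end{lemma}

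\begin{proof}
Let $A(v)=S(v)$, and extend $v$ to a valuation $v'$ of the projective space over
$\overline\KK\simeq\CC$. Then $A(v')=A(v)$ and $S(v')\ge S(v)$. By
Theorem~\ref{th:ytd}, in its version for projective space, $v'$ is monomial in some
basis and $S(v')=S(v)$. The filtration of $v$ is the intersection of the filtrations
of the Galois conjugates of $v'$. Two distinct conjugates would be monomial in a
common basis, and this would force $S(v)<S(v')$. So $v'$ is Galois invariant, and its
flag is defined over $\KK$.

Put $\delta_i=\deg E_i/E_{i-1}$, and let $i(j)$ be the least $i$ with
$Q_j\subset E_i$. Near $P_j$ there is a frame adapted to the flag with
$Q_j=\CC e_{i(j)}$. By \eqref{eq:lattice}, the filtration of $V_m$ by $v_\xi$ refines
to one whose quotients are line bundles indexed by the monomials, of degrees $m\,e(y)$,
where
$$
e(y)=-\sum_i\delta_i(y_i-1)-\sum_j(y_{i(j)}-1)_+ .
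$$
For large $k$ their twists by $mk$ have no $H^1$. So \eqref{eq:Sk} shows that
$\ell S_k(v_\xi)$ is the mean of $(\xi\cdot y)(k+e(y))$, and
$\slope(v_\xi)=-\mathrm{Cov}(\xi\cdot y,e)$. By the property of \eqref{eq:psi}, we may
replace $e$ here by $-\sum p_iy_i$, where $p_i=\pardeg E_i-\pardeg E_{i-1}$. Thus
$\slope(v_\xi)=\frac r{r+1}\sum\xi_i(p_i-\frac1r\pardeg E)$. Summation by parts gives
the formula.
\end{proof}

\subsection{A bound independent of the genus}

\begin{prop}\label{prop:par}
Suppose that the parabolic bundle is semistable and that $k\ge Nr$. Then $L_k$ is
ample, and $A\ge S_k$ on horizontal valuations.
\end{prop}

\begin{proof}
Take a finite Galois cover $\widetilde\Sigma\to\Sigma$ on which $\zeta^\alpha$ is
single-valued near each point over each $P_j$. Let $\widetilde E$ be the modification
of the pull-back of $E$ generated at these points by
$\zeta^{-\alpha}e_1,e_2,\dots,e_r$. Its Galois invariant subbundles come from
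subbundles of $E$, and their degrees are proportional to the parabolic degrees. The
Harder--Narasimhan filtration is invariant, so $\widetilde E$ is semistable. Hence
$\widetilde V=\Sym^{rm}\widetilde E^*\otimes(\det\widetilde E)^m$ is semistable of
degree zero. By \eqref{eq:lattice}, the pull-back of $V_m$ is the subsheaf of
$\widetilde V$ generated over $P_j$ by $\zeta^{m\psi(y_1)}$ times the monomials of
$\widetilde V$.

Fix a monomial order. Let $W\subset V_m$ be a subbundle, and $\widetilde W$ its
saturation in $\widetilde V$. Let $I_j(W)$ be the set of leading monomials of the
fibre of $\widetilde W$ at a point over $P_j$. It is the same at all such points, and
it increases with $W$. The minor of a frame of $\widetilde W$ indexed by $I_j(W)$ is a
unit. The same minor of a frame of $W$ is divisible by
$\prod_{y\in I_j(W)}\zeta^{m\psi(y_1)}$. Since $\deg\widetilde W\le0$, we conclude
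that
\begin{equation}\label{eq:degW}
\deg W(mk)\le m\sum_j\sum_{y\in I_j(W)}\omega(y),\qquad
\omega(y)=\frac kN-\psi(y_1)\ge1 .
\end{equation}
Equality holds for $W=V_m$. So every quotient bundle of $V_m(mk)$ has positive
degree. Hence $V_m(mk)$ is ample, and so is $L_k$.

A globally generated bundle on a curve has $h^0\le\deg+\rk$. Apply this to the
subsheaf of $W(mk)$ generated by global sections, and apply \eqref{eq:degW} to its
saturation. As $\omega>0$, we get
\begin{equation}\label{eq:h0W}
h^0(W(mk))\le\rho_m+m\sum_j\sum_{y\in I_j(W)}\omega(y).
\end{equation}

Let $v$ be horizontal, with subbundles $W^\tau$ as in \eqref{eq:Sk}, and extend $v$ to
$\PP(\widetilde E)$. Near a point over $P_j$, choose a frame $(s_y)$ of $\widetilde V$
compatible with the $\widetilde W^\tau$, whose values at that point have the distinct
leading monomials $y$. Choosing a basis compatible with two filtrations is a device
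of Abban and Zhuang \cite{AZ}. Put
$$
D_j=\frac{\sum_y\omega(y)\dv(s_y)}{m\sum_y\omega(y)} .
$$
The restriction of $D_j$ to the fibre degenerates, under a one-parameter subgroup, to
$\sum_ic_i\{x_i=0\}$, where $c_i$ is the $\omega$-weighted mean of $y_i$. Since $\psi$
is uncorrelated with the $y_i$, we have $c_i\to1$ as $m\to\infty$. By semicontinuity
of the log canonical threshold, $D_j/\max c_i$ is log canonical on the generic fibre.
Hence $v(D_j)\le(1+o(1))A(v)$.

Integrate \eqref{eq:h0W} for $W=W^\tau$ over the bounded range of $\tau$ where
$W^\tau\ne0$, and use \eqref{eq:Sk}. The mean of $\omega$ is $\ell/N$, so
$$
\ell S_k(v)\le\limsup_m\frac\ell N\sum_jv(D_j)\le\ell A(v).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thC}]
Suppose that the parabolic bundle is polystable. We apply Corollary~\ref{cor:exist}
with $k_1=Nr$. We have $\frac14\le\Delta<\frac1e$. By Lemma~\ref{lem:num}, $t>t_*$
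and $\theta\ge\frac16$, because $g\ge1$ or $N\ge3$. The second hypothesis on $k$
says that $\gamma\le r$. For $\ell\ge\max(4,N^2)$ we get
$(1+\gamma)\ell_1C_k\le10\,r^2N\sqrt\ell$. So \eqref{eq:k} holds for
$k\ge Cr^4N^2$, with $C$ an absolute constant.

Let $v$ be horizontal with $A(v)=S_k(v)$. By Proposition~\ref{prop:par} and
concavity, $S_{k'}(v)=A(v)$ for all $k'\ge Nr$. Lemma~\ref{lem:conc} then gives
$A(v)\le S(v)$. Projective space is K-semistable, so $A(v)=S(v)$ and $\slope(v)=0$.
By Lemma~\ref{lem:slope}, $v$ comes from a filtration of $E$ by subbundles with the
same parabolic slope as $E$. By polystability this filtration splits, with each $Q_j$
in one summand. The torus that rescales the summands acts on $X$, so $v$ is a product
valuation. Hence $c_1(L_k)$ contains a CSCK metric.

Conversely, suppose that it does. Let $E'\subset E$ be a proper non-zero subbundle,
and let $v$ be the order of vanishing along $\PP(E')$. Then $A(v)=S(v)$. By
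\eqref{eq:hor} and Lemma~\ref{lem:conc},
$$
0\le\beta(\delta_v)\le(1+\gamma)\slope(v)/\ell .
$$
So the parabolic bundle is semistable, by Lemma~\ref{lem:slope}. If $E'$ has the same
parabolic slope as $E$, then $\beta(\delta_v)=0$, and $v$ comes from a $\CC^*$-action
on $X$. This action is trivial on $\Sigma$, because $v$ is horizontal. It descends to
$\PP(E)$ and fixes the $Q_j$. Its weight decomposition exhibits $E'$ as a parabolic
direct summand. Thus the parabolic bundle is polystable.

Finally $K_X\cdot L_k^{r-1}=d\ell(\gamma-r)$. This vanishes exactly when
$(r-1)\ell=\kappa+\lambda$, and then $k\ge Cr^4N^2$ as soon as $\kappa\ge Cr^5N^2$.
\end{proof}

\section{Gluing results versus Theorem~\ref{thA}}

\subsection{Comparison}

The constructions in \cite{RS1,RS2}, and the higher rank one of Apostolov and Rollin
\cite{AR}, resolve a CSCK orbifold. Their exceptional divisors are very small. In
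Theorem~\ref{thC} the exceptional divisors have the size of the fibres, and no metric
is available to perturb. For $r=2$ the weight is $\alpha=\frac12$, and $X$ is the
simple blow-up studied in \cite{LS}. The iterated blow-ups of \cite{RS2} are not Fano
fibrations, so Theorem~\ref{thA} does not contain the theorem proved there.

The slope \eqref{eq:slope} is a valuative relative of the invariants of fibration
degenerations introduced by Dervan and Sektnan \cite{DS2} and Hattori \cite{Ha1}. We
do not use any comparison with those. Basis type divisors were combined with
semipositivity over a curve by Codogni and Patakfalvi \cite{CP}, in their work on the
CM line bundle.

\subsection{Further remarks}

The condition on thresholds is a real restriction. Blow up $\PP(E)$ along a linear
subspace $\PP^{a-1}$ of a fibre. The proof of Lemma~\ref{lem:num} shows that $1-t_P$
is the mean of $(y_1+\dots+y_a-a)_+$. For $r=2a$ this grows like $\sqrt r$. So for
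large $a$, Theorem~\ref{thA} excludes CSCK metrics in $c_1(L_k)$ for large $k$,
whatever the bundle $E$.

Three questions remain. The first is the borderline case $t(X)=t_*$. The second is to
treat classes that are not anticanonical on the singular fibres, which would allow the
parabolic weights to vary. The third is to extend Theorem~\ref{thB} to strictly
polystable fibrations. For the blow-ups of \S\ref{sec:introex},
Proposition~\ref{prop:par} replaces such an extension.

\section{The slope criterion}

\begin{proof}[Proof of Theorem~\ref{thB}]
If $\pi$ is stable, then $X_\eta$ is K-semistable by Lemma~\ref{lem:conc}. If
$A(v)=S(v)$, the same lemma gives $\slope(v)\ge\ell(A(v)-S_k(v))>0$.

For the converse we adapt the generic limit argument of Blum and Jonsson
\cite[\S6]{BlJ}, treating all the polarisations $L_k$ at once. Suppose that $X_\eta$ is
K-semistable and that $\pi$ is not stable. By Lemmas~\ref{lem:conc}
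and~\ref{lem:basis}, the infimum of $A/S_k$ over horizontal divisorial valuations is
at most $1$ for every $k$. So for each large integer $i$ there is a horizontal
divisorial valuation $v_i$ with
$$
A(v_i)=1,\qquad (i-\lambda)\big(1-S_i(v_i)\big)\le1/i .
$$
The function $\ell(A-S_k)$ is non-decreasing in $k$. Hence
\begin{equation}\label{eq:liminf}
\liminf_iS_k(v_i)\ge1\quad\text{for every fixed }k.
\end{equation}

For positive integers $m,k,p$ with $L_k$ ample, let $U^i_{m,k,p}\subset H^0(X,mL_k)$
be the subspace where $v_i\ge p$. Choose a countable subfield of $\CC$ over which $\pi$
and $F$ are defined, and a non-principal ultrafilter on the indices $i$. The ultrapower
of $\CC$ is isomorphic to $\CC$ over this subfield. We thus obtain subspaces
$U_{m,k,p}$ with the following property. Any constructible condition on finitely many
of the subspaces, which is defined over the subfield and holds for almost all $i$,
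holds for the $U_{m,k,p}$.

Let $\mathfrak b_p$ be the ideal on $X_\eta$ generated by the products of sections
taken from spaces $U_{m_1,k_1,p_1},\dots,U_{m_a,k_a,p_a}$ with $p_1+\dots+p_a\ge p$.
These ideals form a graded sequence, and each is generated by finitely many of the
spaces. The corresponding ideal for the index $i$ has $v_i\ge p$, so its log canonical
threshold is at most $1/p$. This is a constructible condition. Hence
$\lct(\mathfrak b_p)\le1/p$.

Fix $k$ and $\varepsilon>0$. By \cite[\S5]{BL}, for all sufficiently divisible $m$ one
has $S_k\le S_{k,m}+\varepsilon A$ uniformly in the valuation. Moreover $U^i_{m,k,p}=0$
once $p/m$ exceeds a constant independent of $i$, since $A(v_i)=1$. So
\eqref{eq:liminf} gives
\begin{equation}\label{eq:dimU}
\frac1{m\,h^0(mL_k)}\sum_{p\ge1}\dim U_{m,k,p}\ge1-\varepsilon-\frac1m .
\end{equation}
In particular the ideals $\mathfrak b_p$ are non-zero.

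By Jonsson and Musta\c t\u a \cite{JM}, some valuation $v$ of $X_\eta$ computes the log
canonical threshold of the graded sequence, which is at most $1$. After rescaling,
$A(v)\le1$ and $v(\mathfrak b_p)\ge p$ for all $p$. Then $v\ge p$ on $U_{m,k,p}$, and
\eqref{eq:dimU} gives $S_k(v)\ge1$. This holds for every large integer $k$, so
$$
S_k(v)\ge1\ge A(v)\ge S(v).
$$
By Lemma~\ref{lem:conc}, $S_k(v)\le S(v)+O(1/k)$. We conclude that $A(v)=S(v)$ and
$\slope(v)\le0$. So the slope condition fails, as required.
\end{proof}

\end{document}
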